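\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Stable cohomology of varieties over Siegel and $GU(n-1,1)$ Shimura varieties}
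\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a smooth complex variety, flat over the Siegel modular variety of genus $g$, and let $Z_N$ be its covering of level $N$. We prove that $H^a(Z_N,\Q)$ is independent of $N$, for $N$ sufficiently divisible, when $a\leq g-2$. This is a special case of a theorem for arbitrary morphisms and geometric coefficients, whose range is optimal. It implies that, for $g\geq3$, every abelian variety over the field of Siegel modular functions of all levels has finite rank modulo constant points. We prove a similar theorem for all finite \'etale coverings, congruence or not, of Kottwitz's varieties for $GU(n-1,1)$ with $n$ prime. The proof restricts cohomology classes to supersingular families in several characteristics at once.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a connected Shimura variety and let $(X_N)$ be its tower of principal congruence coverings. The cohomology of this tower is studied through Hecke operators. On the arithmetic side, they annihilate Frobenius by the congruence relation of Blasius and Rogawski \cite{BR}. J.-S. Koskivirta proved this relation for $GU(n-1,1)$, with $n$ odd and $p$ inert, by analysing the supersingular locus \cite{Kos}. Its cohomological form is now known for varieties of Hodge type \cite{Wu,DHKZ}. On the topological side, automorphic forms show that the cohomology in low degree is often independent of $N$. For Siegel modular varieties this is a theorem of A. Borel (see \cite{Bo}, and \cite{Ts} for the range). For certain ball quotients it is a theorem of L. Clozel \cite{Cl}.

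\medskip

Now let $\varphi:Z\to X$ be any morphism and put $Z_N=Z\times_XX_N$. For example, $Z$ may be a ramified covering, a non-congruence covering, the complement of a divisor, or a family of varieties over one of these. In general no Hecke operator acts on the tower $(Z_N)$, and neither method applies. In this article we show that supersingular families still control its cohomology, and that Borel's theorem survives.

Let $X$ be the moduli space of complex principally polarized abelian varieties of dimension $g\geq3$ with a level $M$ structure, where $M\geq3$. For $Z$ smooth and connected, define
\[
\delta(\varphi)=\dim(Z\times_XZ)-2\dim Z+\dim X.
\]
This integer is zero if $\varphi$ is flat. If $\varphi$ is quasi-finite, it is the codimension of the image.

\begin{thm}\label{main}
Let $Z$ be a smooth connected quasi-projective complex variety and $\varphi:Z\to X$ a morphism. Let $\V=R^i\pi_*\Q$ for a smooth projective morphism $\pi:T\to Z$, for instance $\V=\Q$. Assume
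\[
a+\delta(\varphi)\leq g-2.
\]
Then there is a level $N_0$ such that $H^a(Z_{N_0},\V)\to H^a(Z_N,\V)$ is bijective for every multiple $N$ of $N_0$. Equivalently, $H^a(Z,\V\otimes\tau)=0$ for all but finitely many irreducible complex representations $\tau$ of the Galois group of the tower.
\end{thm}

The bound $g-2$ cannot be replaced by $g-1$ (remark \ref{sharp}). The case $a=1$ gives a Mordell--Weil theorem for the field $\mathscr{F}_g=\bigcup_N\C(X_N)$ of Siegel modular functions of all levels. For an abelian variety $B$ over a field $L\supset\C$, call a point of $B(L)$ \emph{constant} if it is the image of a point of $A(\C)$ under a homomorphism $A_L\to B$, for some complex abelian variety $A$.

\begin{cor}\label{MW}
Let $g\geq3$, let $L$ be a finitely generated extension of $\mathscr{F}_g$, and let $B$ be any abelian variety over $L$. The quotient of $B(L)$ by its constant points has finite rank.
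\end{cor}

This is false for $g=1$: an elliptic quotient of a modular Jacobian occurs with unbounded multiplicity in the Jacobians of higher level.

The method also applies to $GU(n-1,1)$. Let $n\geq5$ be prime. Let $D$ be a central division algebra of degree $n$ over an imaginary quadratic field, with an involution of the second kind whose unitary group has signature $(n-1,1)$. Write $\Gamma(N)\subset SU(n-1,1)$ for the principal congruence lattices attached to an order of $D$.

\begin{thm}\label{unitary}
Let $\Delta\subset\Gamma(M)$ be any subgroup of finite index, congruence or not, and let $2k<n-1$. Then $H^k(\Delta\cap\Gamma(N),\Q)$ is independent of $N$ for $N$ sufficiently divisible.
\end{thm}

In particular, the first Betti number is bounded in the congruence tower over any $\Delta$. We do not prove that it vanishes. That is the well-known problem of the virtual first Betti number of these lattices.

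\medskip

Theorem \ref{main} is a non-abelian counterpart of the generic vanishing theorems for varieties over an abelian variety \cite{GL,KW,BSS}. Those theorems hold up to the middle degree, but they allow infinitely many exceptional characters. Here the range is smaller and the exceptional set is finite. Apart from the case of automorphic coefficients on $Z=X$, the closest earlier result we know is due to G. Mondello and R. Salvati Manni \cite{MSM}, who treat $a=0$ for divisors and for certain complete intersections. A. Silverberg proved finiteness of the Mordell--Weil groups of universal abelian varieties \cite{Si}. Ranks of other abelian varieties in towers of function fields are studied in \cite{El} for towers of curves and in \cite{MWab} for abelian towers. For congruence $\Delta$, theorem \ref{unitary} is contained in Clozel's theorem, which we use.

\medskip

The proof goes as follows. After a d\'evissage, one is given a class $\eta\neq0$ on a variety proper over $X_N$. The hard Lefschetz theorem provides a class $\eta'$ such that $\eta\cup\eta'$ has a non-zero direct image on $X_N$, of type $(k,k)$ with $k\leq g-2$. Automorphic forms do apply to this direct image, and they show that it is tautological. Non-zero tautological classes are detected on supersingular families over a Lagrangian Grassmannian, provided that $k+1$ different characteristics are used. So $\eta$ is detected over one of these families. A supersingular family in characteristic $p$ lifts unchanged to every level prime to $p$, and we obtain a bound which does not involve $N$. A counting argument removes the condition that $N$ be prime to $p$.

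The families are those of L. Moret-Bailly \cite{MB} when $g=2$, and their higher-dimensional versions belong to the theory of K.-Z. Li and F. Oort \cite{LO}. In the unitary case we use, as in \cite{Kos}, the description of the supersingular locus by I. Vollaard and T. Wedhorn \cite{VW}. Deducing the injectivity of a restriction map from an invariant cycle class is an idea found in the work of T. N. Venkataramana on Shimura subvarieties \cite{Ve}.

\medskip

The article has five sections. The first contains the Hodge theory. In the second we construct the supersingular families and compute their Chern classes. Section 3 deals with reduction modulo $p$. In section 4 we prove theorem \ref{main} and its consequences, and in section 5 we prove theorem \ref{unitary}.

\section*{Notations}
\begin{enumerate}
\item We fix an integer $M\geq3$. The letter $N$ denotes a multiple of $M$, and levels are ordered by divisibility.
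\item In sections 1 to 4, we fix $g\geq3$ and put $d=\frac{g(g+1)}{2}$ and $h=\lfloor\frac g2\rfloor$. Note that $g-2\leq2h-1$.
\item $X_N$ is the quotient of the Siegel half-space by the principal congruence subgroup of level $N$ of $Sp_{2g}(\Z)$, and $X=X_M$. It is smooth and connected of dimension $d$. Its Satake compactification $X_N^*$ is projective, with boundary of dimension $d-g$.
\item $K=\prod_pK_p$ is the Galois group of the tower $(X_N)$ over $X$. For $p\nmid M$ we have $K_p=Sp_{2g}(\Z_p)$.
\item $\E$ is the Hodge bundle, dual to the Lie algebra of the universal abelian scheme, and $\lambda_i=c_i(\E)$.
\item For a constructible complex $P$ on $X$, we use the same letter for its pull-back to $X_N$ and we put
\[
\tH^i(P)=\varinjlim_NH^i(X_N,P)\otimes\C.
\]
This is a smooth representation of $K$. The transition maps are injective, and $H^i(X_N,P)\otimes\C$ is the space of invariants under the Galois group of the tower over $X_N$.
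\item We fix a prime $\ell$, an isomorphism $\overline{\Q}_\ell\simeq\C$ and a generator of $\Z_\ell(1)(\C)$. Cohomology written without coefficients is \'etale cohomology with $\overline{\Q}_\ell$-coefficients. Over $\C$, we identify it with complex Betti cohomology.
\end{enumerate}

\section{Cohomology in characteristic zero}

\subsection{The tautological ring}

Let $q_1,q_2,\dots$ be variables with $\deg q_i=i$. Put $q_0=1$ and $q(u)=\sum_iq_iu^i$. Define
\[
\Lambda=\C[q_1,q_2,\dots]/\bigl(q(u)q(-u)=1\bigr),\qquad R_h=\Lambda/(q_i:i>h).
\]
The graded ring $\Lambda=\bigoplus_k\Lambda^k$ is a polynomial ring in the $q_i$ with $i$ odd, and the squarefree monomials in all the $q_i$, $i\geq1$, form a basis of it (\cite{Mac}, III.8). The ring $R_h$ is the cohomology ring of the Grassmannian of Lagrangian subspaces in a symplectic space of dimension $2h$, with $q_i$ the Chern classes of the universal quotient bundle. The squarefree monomials in $q_1,\dots,q_h$ form a basis of $R_h$ (see \cite{vdG}).

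The de Rham bundle is flat and is an extension of $\E^\vee$ by $\E$. Hence $q_i\mapsto\lambda_i$ defines a homomorphism $\Lambda\to H^\bullet(X_N)$. The classes in its image are called \emph{tautological}.

\subsection{Classes of type $(k,k)$}

As $X_N$ is smooth, $W_{2k}H^{2k}(X_N,\Q)$ is a pure Hodge structure of weight $2k$.

\begin{prop}\label{kk}
If $k\leq g-2$, every class of type $(k,k)$ in $W_{2k}H^{2k}(X_N)$ is tautological.
\end{prop}
\begin{proof}
The map from $L^2$-cohomology $H^{2k}_{(2)}(X_N)\to H^{2k}(X_N)$ is a morphism of mixed Hodge structures (\cite{HZ}, theorem 5.4). Its image is $W_{2k}$, since $L^2$-cohomology is the intersection cohomology of $X_N^*$ \cite{Lo,SS}. By \cite{BC}, the $L^2$-cohomology is the sum of the relative Lie algebra cohomology groups of the representations of $Sp_{2g}(\mathbb{R})$ in the discrete spectrum. The trivial representation contributes the invariant forms, which are polynomials in the Chern forms of $\E$. So it suffices to show that no other irreducible unitary representation has cohomology of type $(k,k)$.

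By \cite{VZ}, a non-trivial irreducible unitary representation with cohomology is a module $A_{\mathfrak q}$, where $\mathfrak q$ is defined by a non-zero vector $x\in\mathbb{R}^g$. Its cohomology has types $(R^++i,R^-+i)$ with $i\geq0$, where
\[
R^\pm=\#\{(i,j):i\leq j,\ \pm(x_i+x_j)>0\}.
\]
Let $c=\max|x_i|$. Let $\alpha$ and $\beta$ be the numbers of coordinates equal to $c$ and to $-c$. Changing $x$ into $-x$ exchanges $R^+$ and $R^-$, so we may assume $\alpha\geq\beta$, and then $\alpha\geq1$. We get
\[
R^+\geq\frac{\alpha(\alpha+1)}2+\alpha(g-\alpha-\beta)\geq(2\alpha-1)+(g-\alpha-\beta)\geq g-1>k.\qedhere
\]
\end{proof}

\subsection{Elementary Hodge modules}

We use M. Saito's algebraic mixed Hodge modules \cite{Sa1,Sa2}. We write ${}^pH^j$ for their cohomology functors and $\D$ for duality. Recall that pure Hodge modules form a semisimple category, and that the direct image of a pure complex by a projective morphism is the direct sum of its shifted cohomology modules. On a projective variety, the cohomology of a pure Hodge module is pure and satisfies the hard Lefschetz theorem.

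\begin{defn}\label{elem}
A Hodge module $P$ on $X$ is \emph{elementary} if it is a direct summand of ${}^pH^j(f_*\Q_Y)$ for some integer $j$, some smooth connected variety $Y$ and some projective morphism $f:Y\to X$. It is then pure of weight $j$.
\end{defn}

\begin{lem}\label{devissage}
Let $\varphi:Z\to X$ and $\V$ be as in theorem \ref{main}.
\begin{enumerate}
\item The simple constituents of ${}^pH^j(\varphi_*\V)$ are Tate twists of elementary modules.
\item We have ${}^pH^j(\varphi_*\V)=0$ for $j<d-\delta(\varphi)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The complex $\varphi_*\V[-i]$ is a direct summand of $(\varphi\pi)_*\Q_T$, and we may assume that $T$ is connected. Write $\varphi\pi=f\circ\iota$, where $\iota:T\to Y$ is a dense open immersion, $Y$ is smooth, $Y\setminus T$ is a simple normal crossings divisor and $f$ is projective. The weight filtration of $\iota_*\Q_T[\dim T]$ has graded pieces which are sums of twisted and shifted constant modules on $Y$ and on the components of the intersections of boundary divisors. All these varieties are smooth, and projective over $X$. The claim follows from the long exact sequences and from semisimplicity.

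(2) Let $r=\dim(Z\times_XZ)$. The points of $X$ whose fibre has dimension $s$ form a constructible set of dimension at most $r-2s$. The stalk of $R^b\varphi_!\V^\vee$ at such a point vanishes unless $b\leq2s$. So the support of $R^b\varphi_!\V^\vee$ has dimension at most $r-b$, which means that $\varphi_!\V^\vee[r]$ lies in perverse degrees $\leq0$. Dually, $\varphi_*\V[2\dim Z-r]$ lies in perverse degrees $\geq0$. Finally, $2\dim Z-r=d-\delta(\varphi)$.
\end{proof}

\subsection{The cup product}\label{cup}

Let $P,Y,f,j$ be as in definition \ref{elem}. Put $m=\dim Y$, $e=m-d$ and $Y_N=Y\times_XX_N$. Choose morphisms $P[-j]\to f_*\Q_Y\to P[-j]$ whose composite is the identity. Fix $k$ with $0\leq k\leq g-2$ and put $a=j+k-d$. Then
\[
H_N:=H^{k-d}(X_N,P)\otimes\C
\]
is a direct summand of $H^a(Y_N)$, compatibly with the mixed Hodge structures. We write $f_*:H^b(Y_N)\to H^{b-2e}(X_N)$ for the Gysin map.

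\begin{prop}\label{pairing}
The Hodge structure on $H_N$ is pure of weight $a$. For every non-zero $\eta\in H_N$ of pure type $(u,v)$, there is a class $\eta'\in H^{2k+2e-a}(Y_N)$ such that $f_*(\eta\cup\eta')\in H^{2k}(X_N)$ is tautological and non-zero.
\end{prop}
\begin{proof}
Let $\iota:X_N\to X_N^*$ be the inclusion and let $P^*=\iota_{!*}P$. The cone of $P^*\to\iota_*P$ lies in perverse degrees $\geq0$ and is supported on the boundary, of dimension $d-g$. So it has no hypercohomology in degrees $<g-d$. Since $k<g$, restriction is an isomorphism
\[
H^{k-d}(X_N^*,P^*)\xrightarrow{\ \sim\ }H^{k-d}(X_N,P).
\]
This proves purity. The same holds for $P'=\D(P)(-m)$, whose intermediate extension is $\D(P^*)(-m)$.

Let $L$ be an ample class on $X_N^*$. By hard Lefschetz, $L^{d-k}\eta\in H^{d-k}(X_N^*,P^*)\otimes\C$ is non-zero. By duality it pairs non-trivially with a class $\eta'\in H^{k-d}(X_N^*,\D(P^*)(-m))\otimes\C$ of pure type, and this type must be $(k+e-u,k+e-v)$. Evaluation maps $P^*\otimes\D(P^*)$ to the dualizing complex of $X_N^*$, and gives a class
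\[
\xi=\eta\cdot\eta'\in H_{2d-2k}(X_N^*,\C).
\]
Its degree with respect to $L$ is the pairing of $L^{d-k}\eta$ with $\eta'$, so $\xi\neq0$. The boundary has no homology in degree $2d-2k>2(d-g)$. Therefore $\xi$ has a non-zero image $\xi^0$ in the Borel--Moore homology group $H^{BM}_{2d-2k}(X_N,\C)=H^{2k}(X_N)$.

Cup product followed by the trace identifies $f_*\Q_Y$ with $\D(f_*\Q_Y)(-m)[-2m]$. The transpose of the chosen projection onto $P[-j]$ is thus a morphism $P'[j-2m]\to f_*\Q_Y$, and the pairing on $f_*\Q_Y$ restricts to the evaluation pairing between $P$ and $P'$. In this way $\eta'$ becomes a class in the lowest weight part of $H^{2k+2e-a}(Y_N)$, and $f_*(\eta\cup\eta')$ is a non-zero multiple of $\xi^0$. Cup product respects mixed Hodge structures, and $f_*$ has bidegree $(-e,-e)$. So $f_*(\eta\cup\eta')$ lies in $W_{2k}$ and has type $(k,k)$. We conclude by proposition \ref{kk}.
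\end{proof}

\section{Supersingular families}

\subsection{Construction}\label{family}

Let $\kappa$ be an algebraically closed field of characteristic $p>2$. For a vector bundle $\mathcal U$ on a $\kappa$-scheme, let $\alpha(\mathcal U)$ be the kernel of Frobenius on the associated vector group. Its Lie algebra is $\mathcal U$ and its Cartier dual is $\alpha(\mathcal U^\vee)$. The functor $\alpha$ is exact and fully faithful.

Let $E$ be a supersingular elliptic curve over $\kappa$. By \cite{MB}, the surface $E^2$ has a polarization whose kernel is the kernel of Frobenius. Give $A_0=(E^2)^h$ the product polarization. Its kernel is $A_0[F]=\alpha(U)$, where $U=\Lie A_0$ has dimension $2h$. The commutator pairing on $\alpha(U)$ corresponds to a symplectic form on $U$.

Let $W_p$ be the Lagrangian Grassmannian of $U$, with universal sequence
\[
0\longrightarrow\cS\longrightarrow U\otimes\mathcal O\longrightarrow\cQ\longrightarrow0,\qquad\cQ\simeq\cS^\vee.
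\]
The finite flat subgroup $\alpha(\cS)$ of $A_0\times W_p$ is maximal isotropic in the kernel of the polarization. So the quotient $A=(A_0\times W_p)/\alpha(\cS)$ is a principally polarized abelian scheme over $W_p$. Put $\mathcal A=A$ if $g$ is even, and $\mathcal A=A\times E$ if $g$ is odd. For $N$ prime to $p$, the quotient map is an isomorphism on $N$-torsion, so \emph{the group scheme $\mathcal A[N]$ is constant}.

\subsection{Chern classes}

Define a homomorphism
\[
\theta_t:\Lambda\longrightarrow R_h[t],\qquad q(u)\longmapsto q(tu)q(-u).
\]
We identify $H^\bullet(W_p)$ with $R_h$ by $q_i=c_i(\cQ)$, and we write $\theta_p$ for the value of $\theta_t$ at $t=p$.

\begin{lem}\label{chern}
The Hodge bundle of $\mathcal A$ has Chern classes $\theta_p(q_i)$. Its determinant is $(\det\cQ)^{\otimes(p-1)}$.
\end{lem}
\begin{proof}
The constant factor $E$ plays no role. Let $\phi:A_0\times W_p\to A$ be the quotient map, and factor the relative Frobenius of $A_0\times W_p$ as $\psi\circ\phi$. The kernel of $\psi$ is $\alpha(\cQ)$, so the kernel of $\Lie\psi$ is $\cQ$. The relative Frobenius of $A$ is $\phi^{(p)}\circ\psi$, and its differential is zero. Hence $\Lie\psi$ takes values in $\ker(\Lie\phi^{(p)})=\cS^{(p)}$. Comparing ranks on each fibre, we get an exact sequence
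\[
0\longrightarrow\cQ\longrightarrow\Lie A\longrightarrow\cS^{(p)}\longrightarrow0.
\]
So the Hodge bundle is an extension of $\cQ^\vee$ by $\cQ^{(p)}$. These two bundles have Chern polynomials $q(-u)$ and $q(pu)$.
\end{proof}

\subsection{Using several primes}

A single family cannot detect all tautological classes of degree $k>h$, because $R_h$ is too small. The next lemma shows that varying $p$ doubles the range.

\begin{lem}\label{several}
Let $0\leq k\leq2h-1$ and let $x\in\Lambda^k$ be non-zero. Among any $k+1$ distinct primes, there is one with $\theta_p(x)\neq0$.
\end{lem}
\begin{proof}
For $y\in\Lambda^i$, the polynomial $\theta_t(y)$ has degree at most $i$ in $t$, and the coefficient of $t^i$ is the image $\overline y$ of $y$ in $R_h$. So it suffices to prove that $\theta_t(x)\neq0$, and we may assume $\overline x=0$.

Then every squarefree monomial occurring in $x$ contains a factor $q_b$ with $b>h$. Write
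\[
x=\sum_{h<b\leq k}q_by_b,\qquad y_b\in\Lambda^{k-b}.
\]
For $h<b\leq k$, the polynomial $\theta_t(q_b)=\sum_i(-1)^{b-i}t^iq_iq_{b-i}$ has degree at most $h$ in $t$, and the coefficient of $t^h$ is $\pm q_hq_{b-h}$. Thus $\theta_t(q_by_b)$ has degree at most $h+k-b$. Take $b$ minimal with $y_b\neq0$. The coefficient of $t^{h+k-b}$ in $\theta_t(x)$ is then $\pm q_h\overline z$, where $z=q_{b-h}y_b$.

As $\Lambda$ is a domain, $z\neq0$. Its degree is $k-h\leq h-1$, so $z$ is a non-trivial combination of squarefree monomials in $q_1,\dots,q_{h-1}$. Therefore $q_h\overline z\neq0$ in $R_h$.
\end{proof}

\section{Reduction modulo $p$}

\subsection{Restriction to a special fibre}\label{restr}

Let $V$ be a valuation ring with fraction field $\C$ and residue field $\kappa$ of characteristic $p\neq\ell$. The field $\kappa$ is algebraically closed, and all localizations of $V$ are strictly henselian. So the derived direct image of $\Z/\ell^i$ by $\mathrm{Spec}\,\C\to\mathrm{Spec}\,V$ is $\Z/\ell^i$. By smooth base change, restriction is an isomorphism $H^\bullet(\sX)\simeq H^\bullet(\sX_\C)$ for every smooth quasi-projective $V$-scheme $\sX$.

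Let $f:\sY\to\sX$ be a proper morphism between two such schemes, with pure relative dimensions differing by $e$. Let $w:W\to\sX_\kappa$ be a morphism of $\kappa$-varieties. We obtain ring homomorphisms
\[
w^*:H^\bullet(\sX_\C)\longrightarrow H^\bullet(W),\qquad\rho:H^\bullet(\sY_\C)\longrightarrow H^\bullet(\sY\times_\sX W).
\]
The map $w^*$ respects the Chern classes of vector bundles on $\sX$.

\begin{lem}\label{gysin}
Let $\eta,\eta'\in H^\bullet(\sY_\C)$. If $\rho(\eta)=0$, then $w^*f_*(\eta\cup\eta')=0$.
\end{lem}
\begin{proof}
Both schemes are smooth over $V$, so there is a trace morphism $Rf_*\overline{\Q}_\ell\to\overline{\Q}_\ell(-e)[-2e]$ on $\sX$. It induces the Gysin map on the generic fibre. Pull it back by $w$. By proper base change, we see that $w^*\circ f_*$ factors through $\rho$. But $\rho(\eta\cup\eta')=\rho(\eta)\cup\rho(\eta')=0$.
\end{proof}

\subsection{Integral models}\label{models}

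Let $f:Y\to X$ be as in definition \ref{elem}. Choose an immersion $X\subset\PP^s$ given by sections of some power $(\det\E)^{\otimes b}$, and a closed immersion $Y\subset\PP^{s'}\times X$ over $X$. There is a finitely generated ring $R\subset\C$, containing $\frac1{6M\ell}$ and $e^{2\pi i/M}$, over which these immersions extend to
\[
\sX\subset\PP^s_R,\qquad\sY\subset\PP^{s'}_R\times_R\sX.
\]
Here $\sX$ is the Siegel moduli scheme of level $M$. The scheme $\sY$ is smooth over $R$ and is cut out by finitely many bihomogeneous polynomials $F_1,\dots,F_r$.

Let $\cP$ be the set of primes which are not invertible in $R$. It contains all but finitely many primes. For $p\in\cP$, choose a valuation ring $V_p$ of $\C$ containing $R$, with residue field $\kappa_p$ of characteristic $p$. A level $M$ structure on the family $\mathcal A$ of \ref{family} defines a morphism $w_p:W_p\to\sX_{\kappa_p}$. Put
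\[
T_p=\sY\times_\sX W_p.
\]

If $p\nmid N$, the Siegel moduli scheme $\sX_N$ of level $N$ over $V_p$ is finite \'etale over $\sX_{V_p}$, with generic fibre $X_N$. Since $\mathcal A[N]$ is constant, $w_p$ lifts to $\sX_N$. The pull-back of $\sY\times_\sX\sX_N$ by this lift is again $T_p$. So \ref{restr} gives maps
\begin{equation}\label{rho}
w_p^*:H^\bullet(X_N)\longrightarrow H^\bullet(W_p),\qquad\rho_p:H^\bullet(Y_N)\longrightarrow H^\bullet(T_p)
\end{equation}
whose targets do not depend on $N$.

\subsection{Betti numbers}

We use the following bound of N. Katz \cite{Ka}.

\begin{thm}\label{katz}
Let $T\subset\mathbb A^\nu$ be defined by $r$ equations of degree at most $\delta$, over an algebraically closed field of characteristic different from $\ell$. Then $\dim H^\bullet_c(T)\leq6\cdot2^r(r\delta+3)^{\nu+1}$.
\end{thm}

\begin{lem}\label{poly}
There are constants $C,c$ such that $\dim H^\bullet(T_p)\leq Cp^c$ for all $p\in\cP$.
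\end{lem}
\begin{proof}
Embed $W_p$ in a projective space $\PP^{s''}$ by the complete linear system of $\det\cQ$. This embedding comes from one over $\Z$, so the number and the degrees of its equations are bounded. It is projectively normal \cite{RR}. By lemma \ref{chern}, the composite $W_p\to\sX_{\kappa_p}\subset\PP^s$ is therefore given by forms of degree $b(p-1)$.

Substitute these forms into $F_1,\dots,F_r$. We find that $T_p\subset\PP^{s'}\times\PP^{s''}$ is cut out by a bounded number of equations of degree $O(p)$. Decompose $\PP^{s'}\times\PP^{s''}$ into its standard affine cells and apply theorem \ref{katz} in each cell. The result follows because $T_p$ is proper.
\end{proof}

\section{Stability}

\subsection{A lemma on representations}

\begin{lem}\label{rep}
Let $K=\prod_pK_p$ be a product of profinite groups and $H$ a smooth complex representation of $K$. Let $\cP$ be a set of primes of positive density, such that $K_p$ has no non-trivial smooth character for $p\in\cP$. Assume that there are $s\geq1$ and $C,c>0$ such that
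\[
\dim H^{K_{p_1}\times\dots\times K_{p_s}}\leq Cp_s^c
\]
whenever $p_1<\dots<p_s$ lie in $\cP$. Then $H$ is finite-dimensional.
\end{lem}
\begin{proof}
The representation $H$ is the sum of its irreducible subrepresentations. Let $\tau=\bigotimes_p\tau_p$ be one of them. Almost all $\tau_p$ are trivial. Let $p_1<\dots<p_s$ be the first $s$ primes of $\cP$ for which $\tau_p$ is trivial. Then $\dim\tau\leq Cp_s^c$.

For every other prime $p\in\cP$ below $p_s$, we have $\dim\tau_p\geq2$. Writing $\nu(x)$ for the number of primes of $\cP$ up to $x$, we get
\[
2^{\nu(p_s)-s}\leq Cp_s^c.
\]
Since $\nu(x)/\log x\to\infty$, this bounds $p_s$ independently of $\tau$. So $H$ is a sum of finitely many spaces $H^{K_{p_1}\times\dots\times K_{p_s}}$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{elemthm}
Let $P$ be an elementary Hodge module on $X$. Then $\tH^{k-d}(P)$ is finite-dimensional for $k\leq g-2$.
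\end{thm}
\begin{proof}
The space is zero for $k<0$, because $P$ is perverse. Let $k\geq0$, and keep the notations of \ref{cup} and \ref{models}. We may assume $a\geq0$. Let $p_0<\dots<p_k$ be primes in $\cP$, and let $N$ be prime to all of them. We claim that the map given by (\ref{rho}),
\[
(\rho_{p_0},\dots,\rho_{p_k}):H_N^{u,v}\longrightarrow\bigoplus_{i=0}^kH^a(T_{p_i}),
\]
is injective on each Hodge component $H_N^{u,v}$ of $H_N$.

Let $\eta\in H_N^{u,v}$ be non-zero and choose $\eta'$ as in proposition \ref{pairing}. Then $f_*(\eta\cup\eta')$ is the image of a non-zero element $x\in\Lambda^k$. By lemma \ref{chern},
\[
w_{p_i}^*f_*(\eta\cup\eta')=\theta_{p_i}(x).
\]
As $k\leq g-2\leq2h-1$, lemma \ref{several} shows that this class is non-zero for some $i$. By lemma \ref{gysin}, $\rho_{p_i}(\eta)\neq0$. This proves the claim.

The pure Hodge structure $H_N\subset H^a(Y_N)$ has at most $a+1$ non-zero components. Lemma \ref{poly} now gives
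\[
\dim H_N\leq(a+1)(k+1)Cp_k^c.
\]
The directed union of the $H_N$, for $N$ prime to $p_0\cdots p_k$, is the space of invariants of $K_{p_0}\times\dots\times K_{p_k}$ in $\tH^{k-d}(P)$. So this space satisfies the same bound. The groups $Sp_{2g}(\Z_p)$ are perfect, and lemma \ref{rep} applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Both assertions say that $\tH^a(\varphi_*\V)=\varinjlim_NH^a(Z_N,\V)\otimes\C$ is finite-dimensional. By the perverse Leray spectral sequence, it is enough to prove this for each $\tH^{a-j}({}^pH^j(\varphi_*\V))$. By lemma \ref{devissage}, it is enough to prove it for $\tH^{a-j}(P)$ with $P$ elementary and $j\geq d-\delta(\varphi)$. In that case $a-j\leq(g-2)-d$, and we apply theorem \ref{elemthm}.
\end{proof}

\begin{rem}\label{sharp}
Let $Z$ be the product of the Siegel varieties of level $M$ in genus $1$ and $g-1$, and let $\varphi:Z\to X$ be the product map. Then $\delta(\varphi)=g-1$. The monodromy group of $Z$ is contained in $SL_2(\widehat\Z)\times Sp_{2g-2}(\widehat\Z)$, so its closure has infinite index in $K$. Hence $\dim H^0(Z_N)$ is unbounded, and theorem \ref{main} fails for $a+\delta(\varphi)=g-1$.
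\end{rem}

\subsection{Consequences}

\begin{proof}[Proof of corollary \ref{MW}]
For suitable $M$, there is a finitely generated extension $L_M\subset L$ of $\C(X_M)$ such that $L=L_M\mathscr F_g$ and $B$ is defined over $L_M$. Choose an affine variety $Z$, smooth over $X=X_M$, with function field $L_M$, such that $B$ extends to a projective abelian scheme $\pi:\mathcal B\to Z$. Put $\V=R^1\pi_*\Q$.

The field $L_N=L_M\C(X_N)$ is the function field of a component $Z_N^0$ of $Z_N$. As $Z_N^0$ is smooth, $B(L_N)=\mathcal B(Z_N^0)$. The constant points of $B(L_N)$ form a divisible group, and the quotient $B_N$ is finitely generated by the Lang--N\'eron theorem \cite{Co}. The Kummer sequence embeds $B_N/\ell^iB_N$ in $H^1(Z_N^0,\mathcal B[\ell^i])$. Passing to the limit and using a polarization, we obtain
\[
\mathrm{rank}\,B_N\leq\dim H^1(Z_N,\V).
\]
By theorem \ref{main} with $a=1$ and $\delta(\varphi)=0$, the right-hand side is bounded. The quotient of $B(L)$ by its constant points is the directed union of the images of the $B_N$, so its rank is finite.
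\end{proof}

\begin{cor}
Let $Z\to X$ be a dominant morphism from an irreducible variety, and let $a\leq g-2$. The dimension of the space of holomorphic $a$-forms on a smooth projective model of $Z_N$ is bounded independently of $N$.
\end{cor}
\begin{proof}
We may shrink $Z$ so that it is affine and smooth over $X$. By mixed Hodge theory, the holomorphic $a$-forms on a smooth compactification of $Z_N$ inject into $H^a(Z_N)$.
\end{proof}

\section{The unitary case}

\subsection{The Shimura variety}

In this section, $n$ and $D$ are as in theorem \ref{unitary}, and $E$ is the centre of $D$. Let $G$ be the group of unitary similitudes of $D$. Let $K(N)\subset G(\mathbb A_f)$ be the principal congruence subgroups attached to the chosen order, and put $\Gamma(N)=G(\Q)\cap K(N)$. Since $N\geq3$, the group $\Gamma(N)$ is a torsion-free cocompact lattice in $SU(n-1,1)$.

We now write $X_N$ for the quotient of the ball by $\Gamma(N)$, and $X=X_M$. By strong approximation, the Galois group of the tower is $K=K(M)\cap G^{\mathrm{der}}(\mathbb A_f)=\prod_pK_p$. For almost all $p$, the group $K_p$ is $SL_n(\Z_p)$ or $SU_n(\Z_p)$, and it has no non-trivial smooth character. Proposition \ref{kk} is replaced by the following result (\cite{Cl}, see also \cite{Kl}).

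\begin{thm}[Clozel]\label{clozel}
For $2k<n-1$, the space $H^{2k}(X_N)$ is spanned by the $k$-th power of the canonical class.
\end{thm}

The variety $X_N$ is a connected component of a projective Shimura variety of PEL type for $G$ \cite{Kot}. For almost all $p$ and all $N$ prime to $p$, its moduli scheme is smooth and projective at $p$. The transition maps between these levels are finite \'etale and Galois. Fix a valuation ring $V_p$ of $\C$ with residue field $\kappa_p$ of characteristic $p$. Let $\sX_N$ be the component of the moduli scheme over $V_p$ whose generic fibre is $X_N$, and put $\sX=\sX_M$.

\subsection{The supersingular locus}

Let $2k+1\leq n$. Let $W_p$ now be the variety of $(k+1)$-dimensional subspaces $U\subset\kappa_p^{2k+1}$ with $U^\perp\subset U$, for the sesquilinear form $\sum_ix_iy_i^p$. It is a smooth projective irreducible Deligne--Lusztig variety of dimension $k$ \cite{VW}.

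\begin{prop}\label{DL}
For almost all $p$ inert in $E$, there is a finite morphism $w_p:W_p\to\sX_{\kappa_p}$ which lifts to $\sX_N$ for every $N$ prime to $p$.
\end{prop}
\begin{proof}
The supersingular locus is the basic locus, and it is non-empty \cite{ViW}. For almost all $p$, the algebra $D$ splits at $p$. By Morita equivalence, the associated Rapoport--Zink space $\mathcal N$ is then the one studied in \cite{VW}. It contains a closed subscheme isomorphic to $W_p$ for each vertex lattice of type $2k+1$, and such lattices exist.

The uniformization theorem (\cite{RZ}, theorem 6.30) gives, for each $\gamma\in G(\mathbb A_f^p)$, compatible morphisms from $\mathcal N_{\mathrm{red}}$ to the moduli schemes of all levels prime to $p$. Each factors through a quotient by a discrete group and is finite on $W_p$ (see also \cite{Kos}, section 4). The group $G(\mathbb A_f^p)$ acts transitively on the connected components of the tower (\cite{Ki}, lemma 2.2.5). So we may choose $\gamma$ such that $W_p$ maps into $\sX$.

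The Galois covering of level $N$ of the whole moduli scheme has a section over $W_p$, so it is trivial over $W_p$. The same is then true of its open and closed part $\sX_N\to\sX$.
\end{proof}

\begin{lem}\label{polyU}
There are constants $C,c$, depending only on $k$, such that every finite \'etale covering $T\to W_p$ of degree $m$ satisfies $\dim H^\bullet(T)\leq Cmp^c$.
\end{lem}
\begin{proof}
Choose successive smooth hyperplane sections $W_p=W^{(k)}\supset\dots\supset W^{(0)}$ in the Pl\"ucker embedding. In each Schubert cell of the Grassmannian, $W^{(i)}$ is defined by a bounded number of equations of degree $O(p)$. By theorem \ref{katz}, its Euler characteristic $\chi_i$ is bounded in absolute value by a polynomial in $p$.

Let $T^{(i)}\subset T$ be the preimage of $W^{(i)}$ and put $\beta_i=\dim H^\bullet(T^{(i)})$. The Euler characteristic of $T^{(i)}$ is its top Chern number, hence equals $m\chi_i$. By the weak Lefschetz theorem, the Betti numbers of $T^{(i)}$ in degrees $<i$ have sum at most $\beta_{i-1}$. By duality, so do those in degrees $>i$. Thus $\beta_i\leq m|\chi_i|+4\beta_{i-1}$, and $\beta_0=m\chi_0$.
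\end{proof}

\subsection{Proof of theorem \ref{unitary}}

Let $f:Y\to X$ be the finite \'etale covering defined by $\Delta$, and let $m$ be its degree. The quotient of the ball by $\Delta\cap\Gamma(N)$ is a component of $Y_N=Y\times_XX_N$, and restriction to a subgroup of finite index is injective on rational cohomology. So it suffices to prove that $H=\varinjlim_NH^k(Y_N)$ is finite-dimensional.

Spread out $f$ over a finitely generated ring and choose the $V_p$ to contain this ring, as in \ref{models}. Let $\cP$ be the set of inert primes, with finitely many removed. We can arrange that, for $p\in\cP$, the map $f$ extends to a finite \'etale covering $\sY\to\sX$, the canonical bundle of $\sX$ is ample, $K_p$ has no non-trivial smooth character, and proposition \ref{DL} holds. Put $T_p=\sY\times_\sX W_p$. For $N$ prime to $p$, a lift of $w_p$ gives a map
\[
\rho_p:H^k(Y_N)\longrightarrow H^k(T_p).
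\]

Let $\eta\in H^k(Y_N)$ be non-zero and let $L$ be the canonical class. By hard Lefschetz and duality, there is a class $\eta'\in H^k(Y_N)$ with $\int_{Y_N}\eta\cup\eta'\cup L^{n-1-k}\neq0$. Hence $f_*(\eta\cup\eta')\neq0$. By theorem \ref{clozel}, this class is a non-zero multiple of $L^k$. As $w_p$ is finite and $W_p$ has dimension $k$, we have $w_p^*L^k\neq0$. Lemma \ref{gysin} shows that $\rho_p(\eta)\neq0$.

So $\rho_p$ is injective for every $N$ prime to $p$, and lemma \ref{polyU} gives $\dim H^{K_p}\leq Cmp^c$. We conclude by lemma \ref{rep} with $s=1$.\qed

\begin{rem}
The division algebra is needed. For the unitary group of a hermitian space over $E$, as in \cite{Kos}, theta series produce holomorphic $1$-forms \cite{Sh}. The first Betti number is then unbounded already in the congruence tower itself.
\end{rem}

\end{document}
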